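\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand\E{\mathbb{E}}
\renewcommand\Pr{\mathbb{P}}
\newcommand\FF{\mathbb{F}}
\newcommand\C{\mathcal{C}}
\newcommand\M{\mathcal{M}}
\newcommand\eps{\varepsilon}
\newcommand\si{\sigma}
\newcommand\al{\alpha}
\newcommand\be{\beta}
\newcommand\ka{\kappa}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\dH{d_{\mathrm H}}
\newcommand\dist{\operatorname{dist}}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}
\title{Sparse graphs: colours and certificates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The coloured neighbourhood metric of Bollob\'as and Riordan compares two sparse
graphs through the local statistics of all their $k$-colourings, for every $k$.
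Hatami, Lov\'asz and Szegedy asked whether taking only $k=2$ gives the same
notion of convergence. We show that no fixed number of colours is enough. In
fact, for every $k$ there is a sequence of graphs of maximum degree $3$ that
converges with $k$ colours but not with $k+1$.

The proof rests on a planted structure that cannot be recovered from a colouring
with few colours by a local rule of any fixed radius. The same construction
disproves the trade-off conjecture for local certification: there are properties
of bounded degree networks whose certificates cannot be shortened by more than an
absolute constant factor, whatever fixed radius the verifier is allowed.
\end{abstract}

\section{Introduction}

The local limit of Benjamini and Schramm~\cite{BS} describes what a large graph of
bounded degree looks like near a typical vertex, and nothing else. To capture
global structure as well, Bollob\'as and Riordan~\cite{BR} proposed colouring the
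graph with $k$ colours in all possible ways, recording for each colouring the
distribution of the coloured ball of radius $r$ about a random vertex, and
comparing the resulting {\em sets} of distributions in the Hausdorff metric.
Hatami, Lov\'asz and Szegedy~\cite{HLS} constructed limit objects for this notion,
which they called {\em local-global convergence}.

The definition involves every radius $r$ and every number $k$ of colours, and one
may wonder whether both parameters are needed. Szegedy~\cite{Sz} has recently
shown that the radius is not: coloured stars determine the topology. As for the
colours, $k=1$ is just local convergence, and Hatami, Lov\'asz and
Szegedy~\cite[Section 2]{HLS} asked whether $k=2$ already gives local-global
convergence. As far as we know, no two values $k\ge2$ have been separated.

There are reasons to expect two colours to be enough. For hyperfinite sequences
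one colour will do~\cite{HLS}. Familiar global structures, such as a bipartition or
a covering map to a fixed graph, can be recovered locally from a very sparse set
of marked vertices. Moreover, one cannot simply argue that two colours carry too
little entropy, since on non-amenable graphs local rules can increase
entropy~\cite{OW,Bzero}. Nevertheless, the answer is no.
Theorem~\ref{th_main} states that {\em every} additional colour gives a strictly
finer notion of convergence, even for graphs of maximum degree $3$ and large girth.

A similar question has been studied in distributed computing. In a proof labelling
scheme~\cite{KKP}, each vertex of a network receives a certificate, and the
vertices check a global property by inspecting their neighbourhoods. Feuilloley,
Fraigniaud, Hirvonen, Paz and Perry~\cite{FFHPP} asked whether $p$ bits at radius
$1$ can always be traded for $O(\lceil p/r\rceil)$ bits at radius $r$, and showed
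that this is so on trees, cycles and grids. This has become known as the {\em
trade-off conjecture}; see~\cite{BFZ}. Filtser and Fischer~\cite{FF} obtained the
conjectured size with radius $O(r\log n)$ in place of $r$.
Theorem~\ref{th_cert} shows that the conjecture itself is false.

Our strategy depends on the compactness built into the definition in~\cite{BR}.
We start from an expander $Y$ on which a certain constraint problem is far from
soluble, and plant a solution in a random lift $X$ of $Y$. If $X$ has a
$k$-colouring that $Y$ cannot imitate, then we rewire $X$ at random, keeping the
statistics of this colouring. The main point is that this destroys the solution.
We replace $Y$ by the rewired graph and repeat; by compactness, the process stops.

Several of the tools are borrowed. The entropy functional and its counting
interpretation are due to Bowen~\cite{Bf1,Bf2}; for their use on random regular
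graphs see~\cite{BaSz}. The constraints are those of a Tanner
code~\cite{Tanner}, whose rigidity on expanders goes back to Sipser and
Spielman~\cite{SS}. Austin, Bowen and Shriver~\cite{ABS} used related codes to
build processes that are not limits of factors of independent labels. The
continuity argument in Section~\ref{sec_plant} is in the spirit of Gamarnik and
Sudan~\cite{GS}. Rewiring a coloured graph without changing its neighbourhoods is
a classical method in finite model theory~\cite{AF}, where Otto~\cite{Otto}
proved a hierarchy theorem for the number of monadic quantifiers. Results of that
kind concern exact properties, while here the two graphs must differ in a way that
survives any $o(n)$ changes.

Throughout, logarithms are natural, $H$ and $I$ denote entropy and mutual
information, and $h$ is the binary entropy function, so $h(p)\le2\sqrt p$. An event
holds {\em whp} if its probability tends to $1$ with the number of vertices. Our
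constants are not optimized.

\section{Convergence with $k$ colours}

Given a finite graph $G$ and a map $b:V(G)\to[k]$, consider the distribution of the
isomorphism type of the coloured rooted ball of radius $r$ about a uniformly random
vertex. Let $\M_{k,r}(G)$ be the set of these distributions as $b$ varies, and let
$\dH$ be the Hausdorff distance arising from total variation distance. A sequence
$(G_n)$ of graphs with uniformly bounded degrees is {\em $k$-convergent} if
$(\M_{k,r}(G_n))$ is Cauchy with respect to $\dH$ for every $r$. Merging colours
shows that $(k+1)$-convergence implies $k$-convergence. Local-global convergence
means $k$-convergence for all $k$.

\begin{theorem}\label{th_main}
For every $k\ge2$ there is a sequence of graphs with maximum degree $3$ and girth
tending to infinity that is $k$-convergent but not $(k+1)$-convergent.
\end{theorem}

It is more convenient to work with labelled edges. We fix once and for all a
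multiple $m$ of $20$ that is at least $10^{40}$, and large enough for
Lemma~\ref{l_spec} below. An {\em $m$-graph} $X$ is a finite set $V$ with
permutations $\si_1,\ldots,\si_m$; the edge $(x,i)$ runs from $x$ to $\si_ix$. Its
girth is that of the underlying multigraph. Inside probabilities and expectations,
$x$ is a uniformly random vertex and $\si=\si_i$ for an independent uniformly
random $i$. Thus any function on $V$, or {\em colouring}, is a random variable.
We write $\mu(A)=|A|/|V|$ and $\ip uv=\E\,u(x)v(x)$.

The free group $\Gamma$ on $m$ generators acts on $V$. Let $B_r$ be its ball of
radius $r$, and for a colouring $b$ set
\[
 b^r(x)=(b(gx))_{g\in B_r}.
\]
For an $m$-graph, $\M_{k,r}(X)$ denotes the set of distributions of $b^r$ with
$b:V\to[k]$.

We call $X$ a {\em lift} of $Y$ if it comes with a map $\pi:V(X)\to V(Y)$ that
commutes with every $\si_i$ and has fibres of equal size. Then
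$\M_{k,r}(Y)\subset\M_{k,r}(X)$, and the girth of $X$ is at least that of $Y$.
Let $(Pv)(x)=m^{-1}\sum_iv(\si_ix)$, and let $\la(X/Y)$ be the norm of $P$ on the
functions with mean zero on every fibre. We call $X$ an {\em expander} if $P$ has
norm at most $1/100$ on the functions with mean zero. In this case
\begin{equation}\label{mix}
 \Pr(x\in A,\ \si x\in A)\le\mu(A)^2+\mu(A)/100
\end{equation}
for every $A\subset V$. If $Y$ is an expander and $\la(X/Y)\le1/100$, then $X$ is
an expander.

A {\em code} is a set $\C\subset\FF_q^{2m}$, where $q$ is prime. A map
$\eta:V\to\C$, with coordinates $\eta_1,\ldots,\eta_{2m}$, {\em satisfies} the edge
$(x,i)$ if
\[
 \eta_i(x)=\eta_{m+i}(\si_ix).
\]
It is an {\em $\eps$-solution} if it satisfies all but at most a fraction $\eps$
of the edges, and a {\em solution} if it satisfies them all. Changing an
$\eps$-solution at a fraction $\delta$ of the vertices gives an
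$(\eps+2\delta)$-solution.

\begin{theorem}\label{th_lab}
For every $k\ge2$ there is a code $\C$ with $|\C|\le k^{O(1)}$ and the following
property. For all $r\ge1$ and $\delta>0$ there are expanders $X$ and $Y$ of girth
greater than $r$ such that
\[
 \dH\bigl(\M_{k,r}(X),\M_{k,r}(Y)\bigr)\le\delta,
\]
$X$ has a solution, and $Y$ has no $10^{-43}$-solution.
\end{theorem}

This result will occupy the next four sections. First we deduce the sharp
statement from it.

\begin{proof}[Proof of Theorem~\ref{th_main}]
Choose $L_0\ge3m+3$ with $(1+1/k)^{L_0}\ge k$. Apply Theorem~\ref{th_lab} with
$k^{L_0}$ colours, $r=n$ and $\delta=1/n$, obtaining $X_n$ and $Y_n$. Passing to a
subsequence, we may assume that $\M_{j,r}(X_n)$ and $\M_{j,r}(Y_n)$ converge for
all $j$ and $r$. Let $\ell$ be the least $j$ for which the two limits differ for
some $r$. Then $k^{L_0}<\ell\le|\C|$, and for each $j\ge\ell$ the limits differ for
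some $r$. Let $L\ge L_0$ be maximal with $k^L<\ell$. Then
\begin{equation}\label{between}
 k^L<\ell\le k^{L+1}\le(k+1)^L.
\end{equation}

Given an $m$-graph $X$, form a graph $G(X)$ by replacing each vertex $x$ by a block
of $L$ vertices. The block consists of a path $v_1(x)\cdots v_{2m}(x)$, a leaf
attached to $v_1(x)$, a pendant path with $L-3m-1\ge2$ vertices attached to
$v_{2m}(x)$, and vertices $w_1(x),\ldots,w_m(x)$, where $w_i(x)$ is joined to
$v_i(x)$ and to $v_{m+i}(\si_ix)$. The graph $G(X)$ has maximum degree $3$, and
its girth is at least that of $X$.

The vertices of degree $3$ are exactly the $v_j(x)$, and among these only the
$v_1(x)$ are adjacent to leaves. Hence the blocks, the position of each vertex in
its block, and the labelled edges of $X$ can all be read off from balls of bounded
radius. Also, the $j$-colourings of $G(X)$ correspond to the $j^L$-colourings of
$X$. It follows that for all $j$ and $r$ there are an $R$ and linear maps $\Phi$,
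$\Psi$ such that
\[
 \M_{j,r}(G(X))=\Phi\bigl(\M_{j^L,R}(X)\bigr),\qquad
 \M_{j^L,r}(X)=\Psi\bigl(\M_{j,R}(G(X))\bigr)
\]
whenever $X$ has large enough girth. (For $\Psi$ we condition on the root being some
$v_1(x)$, an event of probability exactly $1/L$.) By \eqref{between}, the sequence
$G(X_1),G(Y_1),G(X_2),G(Y_2),\ldots$ is $k$-convergent but not $(k+1)$-convergent.
\end{proof}

\section{Random rewirings}

For colourings $\al$ and $\be$ of an $m$-graph we write $\al\si_i$ for
$\al\circ\si_i$. Following Bowen~\cite{Bf1}, set
\[
 F(\al)=H(\al)-\sum_{i=1}^mI(\al;\al\si_i),\qquad
 F(\be\mid\al)=F(\al,\be)-F(\al),
\]
where $(\al,\be)$ is the joint colouring. Then
\[
 F(\be\mid\al)=H(\be\mid\al)-\sum_iD_i(\be\mid\al),
\]
where $D_i(\be\mid\al)=2H(\be\mid\al)-H(\be,\be\si_i\mid\al,\al\si_i)$. Note that
$D_i(\be\mid\al)$ is the expected relative entropy of the law of $(\be,\be\si_i)$
given $(\al,\al\si_i)$, with respect to the product of the law of $\be$ given
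$\al$ and the law of $\be\si_i$ given $\al\si_i$. By the chain rule,
\begin{equation}\label{Dlow}
 D_i(\be\mid\al)\ge I(\be\,;\,\al\si_i,\be\si_i\mid\al),
\end{equation}
and the same holds with the two ends of the edge exchanged.

The next two lemmas are versions of results in~\cite{Bf1,Bf2}; we include the short
proofs.

\begin{lemma}\label{l_split}
If $\pi$ is a colouring and $b:V\to[k]$, then $F(b^r\mid\pi)\le\log k$ for every $r$.
\end{lemma}
\begin{proof}
We have $F(b\mid\pi)\le H(b\mid\pi)\le\log k$. Add the remaining coordinates
$x\mapsto b(gx)$ one at a time, in order of the length of $g$. Each new coordinate
$\be$ is a function of $\al\si_i$ or of $\al\si_i^{-1}$ for some $i$, where $\al$ is
the colouring built so far. By \eqref{Dlow} or its reverse,
$D_i(\be\mid\al)\ge H(\be\mid\al)$, so $F$ does not increase.
\end{proof}

An {\em $\al$-rewiring} of $X$ is an $m$-graph on the same vertex set in which, for
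each $i$, the pair $(\al,\al\si_i)$ has the same law as in $X$. A {\em random}
$\al$-rewiring is one chosen uniformly.

\begin{lemma}\label{l_count}
For every $Q$ there is an $n_0$ such that the following holds. If $X$ has $n\ge n_0$
vertices and $\al$ takes at most $Q$ values then, with probability at least $1-1/n$,
a random $\al$-rewiring of $X$ satisfies $F(\be\mid\al)\ge-n^{-1/2}$ for all
$\be:V\to[Q]$.
\end{lemma}
\begin{proof}
Let the classes of $\al$ have sizes $n_a$. The number of permutations sending
exactly $n_{aa'}$ vertices from class $a$ to class $a'$, for all $a$ and $a'$, is
\[
 \frac{\prod_a(n_a!)^2}{\prod_{a,a'}n_{aa'}!}
 =n!\exp\bigl(-nI(\al;\al\si_i)+O_Q(\log n)\bigr).
\]
Apply this to $(\al,\be)$ as well. For a given $\be$, the probability that the $m$
laws of $(\al,\be,\al\si_i,\be\si_i)$ take prescribed values is at most
$\exp(-n\sum_iD_i(\be\mid\al)+O_Q(\log n))$. At most $\exp(nH(\be\mid\al))$
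colourings $\be$ are compatible with these laws, and there are $n^{O_Q(1)}$ choices
for the laws. So the failure probability is at most $n^{O_Q(1)}e^{-\sqrt n}$.
\end{proof}

We shall rewire many times, so we need a bound on expansion that does not
deteriorate. The passage from sets to functions at the end of the following proof
is a crude form of a lemma of Bilu and Linial~\cite{BL}.

\begin{lemma}\label{l_spec}
Fix an $m$-graph with a colouring $\al$, and take a random $\al$-rewiring of the
disjoint union of $N$ copies of it. Let $\Pi$ denote conditional expectation given
$\al$. Then, as $N\to\infty$, whp $\|P-\Pi P\Pi\|\le1/300$.
\end{lemma}
\begin{proof}
Set $M=P-\Pi P\Pi$ and $\ka=10^{-7}$, and let $n$ be the number of vertices. We first
show that whp
\begin{equation}\label{disc}
 |\ip{1_A}{M1_B}|\le4\ka\mu(U)
\end{equation}
for all sets $A$ and $B$, where $U=A\cup B$. Let $d=\Pi1_U$.

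Suppose that $|U|=\ell<\sqrt n$. Every class of $\al$ has $\Theta(n)$ vertices, so
$\max d=o(1)$ and $\ip{1_A}{\Pi P\Pi1_B}=o(\mu(U))$. Given the functions $\al\si_i$,
each $\si_i$ is made up of independent uniform bijections onto the classes. So the
expected number of $\ell$-sets spanning at least $2\ell$ edges is at most
\[
 \binom n\ell2^{m\ell}O(\ell/n)^{2\ell}=O(\ell/n)^\ell,
\]
which has sum $o(1)$ over $1\le\ell<\sqrt n$. Thus whp
$\ip{1_A}{P1_B}\le2\mu(U)/m$ for all such sets, and \eqref{disc} holds for them.

Now let $|U|\ge\sqrt n$, and assume the conclusion of Lemma~\ref{l_count}. Set
$\be=(1_A,1_B)$. Conditional on $i$, $\al(x)$ and $\al(\si x)$, let $D$ be the
relative entropy whose mean is $D_i(\be\mid\al)$, and let $p$ be the probability that
$x\in A$ and $\si x\in B$. Put $p_0=\Pi1_A(x)\,\Pi1_B(\si x)$, so that
$\ip{1_A}{M1_B}=\E(p-p_0)$. Write $d_-\le d_+$ for the two numbers $d(x)$ and
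$d(\si x)$. Let $\omega(\tau)=1/\log(3e/\tau)$, an increasing function from $[0,1]$
to $[0,1)$ with $\omega(0)=0$.

On a class where $U$ has density $d>0$, the entropy of $\be$ is at most
$h(d)+d\log3\le d/\omega(d)$. Given $\tau>0$, apply Lemma~\ref{l_count} to the
colouring that equals $\be$ where $d\ge\tau$ and is constant elsewhere. This gives
\[
 m\,\E\bigl(D1_{\{d_-\ge\tau\}}\bigr)\le
 \E\bigl(1_{\{d\ge\tau\}}\,d/\omega(d)\bigr)+n^{-1/2}.
\]
Integrating with respect to the measure with distribution function $\omega$, we obtain
\begin{equation}\label{weighted}
 m\,\E\bigl(D\omega(d_-)\bigr)\le\mu(U)+n^{-1/2}\le2\mu(U).
\end{equation}

We claim that $|p-p_0|\le\ka d_++KD\omega(d_-)$ for an absolute constant $K$. If
$d_-=0$, then $p=p_0=0$. Choose $0<\tau_0\le\ka$ such that
$\log(\ka/(e\tau))\ge1/(2\omega(\tau))$ for $0<\tau<\tau_0$. If $d_-\ge\tau_0$, then
Pinsker's inequality gives $|p-p_0|\le\sqrt D\le\ka\tau_0+D/(\ka\tau_0)$, which
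suffices. If $0<d_-<\tau_0$, then $p_0\le d_-d_+\le\ka d_+$, so we may assume that
$p>\ka d_+$. In this case
\[
 D\ge p\log(p/p_0)-p\ge p\log\bigl(\ka/(ed_-)\bigr)\ge p/(2\omega(d_-)),
\]
and the claim follows. Since $\E d_+\le2\mu(U)$, the claim and \eqref{weighted}
imply \eqref{disc}, provided $m\ge K/\ka$. This is our remaining condition on $m$.

Since $M$ is a difference of two doubly stochastic operators, we also have
$|\ip{1_A}{M1_B}|\le\min\{\mu(A),\mu(B)\}$. For non-negative $u$ and $v$, write
\[
 \ip u{Mv}=\int_0^\infty\!\!\int_0^\infty
 \ip{1_{\{u>s\}}}{M1_{\{v>s'\}}}\,ds\,ds'.
\]
Use \eqref{disc} where $1/L\le s/s'\le L$, and the trivial bound elsewhere. This gives
\[
 |\ip u{Mv}|\le\bigl(2\ka L+1/(2L)\bigr)(\|u\|^2+\|v\|^2).
\]
Taking $L=1/(2\sqrt\ka)$ and splitting general functions into positive and negative
parts, we find that $\|M\|\le8\sqrt\ka<1/300$.
\end{proof}

\section{Codes and their solutions}

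Set $t=m/20$. We need a code with large distance that looks like the whole of
$\FF_q^{2m}$ to suitably truncated product tests.

\begin{lemma}\label{l_code}
For every large enough prime $q$ there is a code $\C$ with $|\C|=q^{2t+4}$ such that
the following hold, where $c$ is uniform on $\C$.

(i) The coordinates $c_1,\ldots,c_{2m}$ are uniform and pairwise independent.

(ii) Distinct words agree in at most $m/4$ coordinates, and no word $w$ has
$w_i=w_{m+i}$ for more than $m/4$ values of $i$.

(iii) If $f_1,\ldots,f_{2m}:\FF_q\to[0,\infty)$ each have mean $1$, then
\[
 \E\min\Bigl\{\prod_jf_j(c_j),\,q^t\Bigr\}\le e.
\]
\end{lemma}
\begin{proof}
Let $\C$ be the union of $q^{2t+2}$ independent uniformly random translates of the
plane $\{(u+jv)_{j=1}^{2m}:u,v\in\FF_q\}$. Distinct words of one translate agree in at
most one coordinate. As $m/4=5t$, the probability that two words from different
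translates agree in more than $m/4$ coordinates, or that the second part of (ii)
fails, is $O(q^{4t+8-5t})=o(1)$. Outside this event the translates are disjoint, and
(i) and (ii) hold.

For (iii), round the values of each $f_j$ up to multiples of $1/q$. There are at most
$(q^2+1)^{2mq}$ rounded systems. For each of them, the average of the truncated
product over one translate lies in $[0,q^t]$, and has expectation at most
$(1+1/q)^{2m}\le3/2$. By Hoeffding's inequality, the average over all translates
exceeds $5/2$ with probability at most $e^{-2q^2}$. A union bound completes the proof.
\end{proof}

From now on $\C$ is such a code. For $\eta:V\to\C$ and a colouring $\al$, let
$\dist(\eta,\al)$ be the minimum of $\Pr(\eta\ne\phi\circ\al)$ over all $\C$-valued
functions $\phi$. For $T\subset V$, let $\eta^T$ be obtained from $\eta$ by replacing
its values on $T$ by a new symbol $*$. The next lemma shows that the inequality of
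Lemma~\ref{l_count} forces a good approximate solution to be almost a function of $\al$.

\begin{lemma}\label{l_desc}
Let $1/m\le\eps\le10^{-4}$, and let $\eta$ be an $\eps$-solution of $X$. Suppose that
either $X$ is an expander with at least $100$ vertices, or $\eta$ is a solution. If
$F(\eta^T\mid\al)\ge-3$ for every $T\subset V$, then $\dist(\eta,\al)\le150\sqrt\eps$.
\end{lemma}
\begin{proof}
Start with $T=\emptyset$. As long as some vertex outside $T$ has more than $m/8$
outgoing edges that are unsatisfied or lead into $T$, add it to $T$. If $\eta$ is a
solution then $T$ stays empty. Otherwise, by \eqref{mix}, at every stage
\[
 \mu(T)/8\le\eps+\mu(T)^2+\mu(T)/100.
\]
So $\mu(T)$ never lies in $(16\eps,1/32]$. As it increases in steps of at most $1/100$,
we finish with $\mu(T)\le16\eps$.

Call an edge {\em good} if it is satisfied and has no end in $T$; all but a fraction
at most $33\eps$ of the edges are good. Let $\chi_i(x)$ indicate that $(x,i)$ is good.
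Set $z_i(x)=\eta_i(x)$ if it is, and $z_i(x)=*$ if not. Then $z_i$ is a function of
$(\eta^T,\chi_i)$, and also of $(\eta^T\si_i,\chi_i)$. Hence, using \eqref{Dlow},
\[
 H(z_i\mid\al)\le H(\chi_i)+I(\eta^T;\eta^T\si_i\mid\al,\chi_i)
 \le2H(\chi_i)+D_i(\eta^T\mid\al).
\]
Writing $\Sigma=\sum_iH(z_i\mid\al)$, our assumption gives
\[
 \Sigma\le2mh(33\eps)+H(\eta^T\mid\al)+3.
\]

If $x\notin T$, then at least $3m/8$ of the edges $(x,i)$ with $i\le m/2$ are good.
By Lemma~\ref{l_code}(ii), $(z_i)_{i\le m/2}$ therefore determines $\eta^T$, and so
does $(z_i)_{i>m/2}$. Thus $H(\eta^T\mid\al)\le\Sigma/2$, and
$\Sigma/m\le4h(33\eps)+6\eps$.

Let $w_i$ be a most likely value of $z_i$ given $\al$, so that
$\Pr(z_i\ne w_i)\le H(z_i\mid\al)$. The average over $i\le m$ of
$\Pr(\eta_i\ne w_i)$ is at most $4h(33\eps)+39\eps\le50\sqrt\eps$. So, outside a
fraction $150\sqrt\eps$ of the vertices, $\eta_i=w_i$ for more than $2m/3$ values of
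$i\le m$. At most one codeword has this property, and it depends only on $\al$.
\end{proof}

The loss from $\eps$ to $150\sqrt\eps$ cannot be sustained an unbounded number of
times. The following gap will prevent it from accumulating.

\begin{lemma}\label{l_gap}
Let the expander $X$ be a lift of $Y$ with projection $\pi$, and let $\eta$ be an
$\eps$-solution of $X$. If $\dist(\eta,\pi)\le1/5$, then $\dist(\eta,\pi)\le50\eps$.
\end{lemma}
\begin{proof}
Let $x'$ be uniform on the fibre containing $x$. Set
$u(x)=\Pr(\eta(x')\ne\eta(x)\mid x)$ and $z=\E u$. Taking the most common value on each
fibre shows that $\dist(\eta,\pi)\le z$.

If $\eta(x)\ne\eta(x')$, then $\eta_i(x)\ne\eta_i(x')$ for at least $3m/4$ values of
$i\le m$. For these we have $\eta(\si_ix)\ne\eta(\si_ix')$, unless $(x,i)$ or $(x',i)$
is unsatisfied. Since $\si_ix'$ is uniform on the fibre containing $\si_ix$,
\[
 \E\min\{u(x),u(\si x)\}\ge3z/4-2\eps.
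\]
On the other hand, applying \eqref{mix} to the level sets of $u$ gives
\[
 \E\min\{u(x),u(\si x)\}\le\E\min\{u(x),u(x'')\}+z/100,
\]
where $x''$ is uniform on $V$ and independent of $x$.

Let $A$ be a set with $\mu(A)\le1/5$ outside which $\eta$ is a function of $\pi$. If
$\eta(x)\ne\eta(x')$ then $x$ or $x'$ lies in $A$, so by symmetry
$\E(u1_{V\setminus A})\le z/2$. Bounding the last minimum by $u(x)$ when $x\notin A$,
and by $u(x'')$ when $x\in A$, we see that its mean is at most $z/2+z/5$. Altogether
$z/25\le2\eps$.
\end{proof}

We also need somewhere to start.

\begin{lemma}\label{l_start}
There are expanders of arbitrarily large girth with no $10^{-6}$-solution.
\end{lemma}
\begin{proof}
Take $m$ independent uniformly random permutations of a large set; this is a random
$\al$-rewiring with $\al$ constant. The numbers of cycles of lengths $1,\ldots,g$
converge to independent Poisson variables (see~\cite{DJPP}), so the girth exceeds $g$
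with probability bounded away from zero. By Lemmas~\ref{l_count}, \ref{l_spec}
and~\ref{l_desc}, whp we obtain an expander in which any $10^{-6}$-solution is
constant outside a fraction $0.15$ of the vertices. The corresponding constant map
would be a $0.31$-solution, contradicting Lemma~\ref{l_code}(ii).
\end{proof}

\section{Planting a solution}\label{sec_plant}

Given $k\ge2$, fix a prime $q$ large enough for Lemma~\ref{l_code}, with
\begin{equation}\label{qdef}
 \log q\ge720m\qquad\hbox{and}\qquad\log q>320(\log(2k)+3).
\end{equation}
We may take $q$, and hence $|\C|$, to be at most $k^{O(1)}$. It is essential that $q$
does not depend on the radius $r$ in the following result, which is the heart of the
paper.

\begin{theorem}\label{th_plant}
Let $Y$ be an expander and let $r\ge1$. There are arbitrarily large lifts $X$ of $Y$
such that $\la(X/Y)\le1/200$, $X$ has a solution, and the following holds. If
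$b:V(X)\to[k]$, $1/m\le\eps\le10^{-4}$, and $\eta$ is an $\eps$-solution of $X$ that
is a function of $(\pi,b^r)$, then $\dist(\eta,\pi)\le150\sqrt\eps$.
\end{theorem}

We begin with the construction. Take $|\C|/q$ vertices of each type
$(y,w)\in V(Y)\times\C$, and write $(\pi(x),c(x))$ for the type of $x$. By
Lemma~\ref{l_code}(i), we can choose $\si_i$ to send exactly one vertex of type $(y,w)$
to each type $(\si_iy,w')$ with $w'_{m+i}=w_i$. Let $X$ be a random
$(\pi,c)$-rewiring of many disjoint copies of this $m$-graph.

Then $X$ is a lift of $Y$, and $c$ is a solution, uniform on $\C$ and independent of
$\pi$. Given $\pi$ and the shared symbol $c_i$, the words $c$ and $c\si_i$ are
independent. In particular,
\begin{equation}\label{Fc}
 F(c\mid\pi)=\log|\C|-m\log q.
\end{equation}
Let $u$ and $v$ be functions of $(\pi,c)$ with mean zero on every fibre, and set
$u_i=\E(u\mid\pi,c_i)$. Then $\ip u{v\si_i}=\ip{u_i}{v\si_i}$. The $u_i$ are orthogonal
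by Lemma~\ref{l_code}(i), so $\sum_i\|u_i\|^2\le\|u\|^2$, and
$|\ip u{Pv}|\le m^{-1/2}\|u\|\|v\|$.

By Lemmas~\ref{l_count} and~\ref{l_spec}, we may thus fix an arbitrarily large $X$ in
which $\la(X/Y)\le m^{-1/2}+1/300\le1/200$, so that $X$ is an expander, and in which
\begin{equation}\label{gen}
 F(\xi\mid\pi,c)\ge-1
\end{equation}
for every colouring $\xi$ with at most $Q=|V(Y)|(2k)^{|B_r|}$ values.

We measure what a colouring $\xi$ knows about the planted solution by
\[
 J(\xi)=\sum_{j=1}^{2m}I(c_j;\xi).
\]
By \eqref{Fc}, knowing everything makes $F(\xi\mid\pi)$ very negative. In contrast,
knowing a moderate amount makes it large and positive.

\begin{lemma}\label{l_barrier}
Let $\xi$ be a colouring of $X$ with at most $Q$ values that determines $\pi$. If
$J(\xi)\le2\log q$, then $F(\xi\mid\pi)\ge J(\xi)/320-3$.
\end{lemma}

Let us first see how this barrier is used.

\begin{proof}[Proof of Theorem~\ref{th_plant}]
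For $b:V\to[2k]$, set $\xi_b=(\pi,b^r)$. By Lemma~\ref{l_split},
$F(\xi_b\mid\pi)\le\log(2k)$. So by Lemma~\ref{l_barrier} and \eqref{qdef},
$J(\xi_b)$ cannot lie in $[\log q,2\log q]$.

If $b$ is constant, then $J(\xi_b)=0$. Recolouring one vertex changes $\xi_b$ at no
more than $|B_r|$ vertices. Since $J(\xi_b)$ is a continuous function of the law of
$(\xi_b,c)$, which lives on a fixed finite set, it then changes by less than $\log q$
if $X$ is large enough. Recolouring the vertices one at a time, we conclude that
$J(\xi_b)<\log q$ for {\em every} $b$. If $\be$ is a function of $\xi_b$, then
$J(\pi,\be)\le J(\xi_b)$, so Lemma~\ref{l_barrier} gives $F(\be\mid\pi)\ge-3$.

Now let $b$ and $\eta$ be as in the theorem. For any $T$, the colouring $\eta^T$ is a
function of $\xi_{b'}$, where $b'=(b,1_T)$ takes at most $2k$ values. Hence
$F(\eta^T\mid\pi)\ge-3$, and Lemma~\ref{l_desc} applies with $\al=\pi$.
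\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_barrier}]
We shall twice use Gibbs' inequality: if $z$ is a random element of a finite set
$\Omega$, and $e^{W}$ has average at most $K$ over $\Omega$, then
$\log|\Omega|-H(z)\ge\E W(z)-\log K$.

By \eqref{gen} we have $F(\xi,c)\ge F(\pi,c)-1$, that is,
$F(\xi\mid\pi)\ge F(c\mid\pi)-F(c\mid\xi)-1$. With \eqref{Fc}, this reads
\begin{equation}\label{e1}
 F(\xi\mid\pi)\ge I(c;\xi)-\sum_{i=1}^m\bigl(\log q-D_i(c\mid\xi)\bigr)-1.
\end{equation}
For each value of $\xi$, let $f_j(z)=q\,\Pr(c_j=z\mid\xi)$, a function on $\FF_q$ with
mean $1$. Let $a_j(x)=\log f_j(c_j(x))$, using the value $\xi(x)$. Then
$a_j\le\log q$, $\E a_j=I(c_j;\xi)$ and $\E e^{-a_j}\le1$. Since
$a_j\ge1-e^{-a_j}$, for any $A\subset V$ we have
\begin{equation}\label{neg}
 \E(a_j1_A)\ge\mu(A)-1.
\end{equation}

Set $S=\sum_ja_j$. Call $x$ {\em heavy} if $S(x)>t\log q$, and {\em light} otherwise.
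Let $A$ be the set of light vertices, and let $\rho=1-\mu(A)$. By \eqref{neg} and
\eqref{qdef},
\[
 2\log q\ge J(\xi)=\E S\ge\rho t\log q-2m\rho\ge\tfrac12\rho t\log q,
\]
so $\rho\le1/100$. Applying Gibbs' inequality and Lemma~\ref{l_code}(iii)
conditionally on $\xi$, we obtain
\begin{equation}\label{e2}
 I(c;\xi)\ge\E\min\{S,t\log q\}-1=\E(S1_A)+\rho t\log q-1.
\end{equation}

Next fix $i$. Let $z=c_i(x)=c_{m+i}(\si_ix)$, and write $a=a_i(x)$ and
$a'=a_{m+i}(\si_ix)$. Relative entropy cannot increase if we keep only coordinate $i$
of the first word and coordinate $m+i$ of the second. Hence
\[
 D_i(c\mid\xi)\ge2\log q-\E(a+a')-H(z\mid\xi,\xi\si_i).
\]
Let $W=a$ if $x$ is heavy and $\si_ix$ is light, let $W=a'$ if $x$ is light and
$\si_ix$ is heavy, and let $W=(a+a')/2$ otherwise. Condition on $\xi$, on $\xi\si_i$,
and on which ends are heavy. Then $e^W$ is a function of $z$ with average at most $1$
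over $\FF_q$; in the third case this follows from the Cauchy--Schwarz inequality.
Revealing which ends are heavy reduces the entropy of $z$ by at most $2h(\rho)$. So
Gibbs' inequality gives $\log q-H(z\mid\xi,\xi\si_i)\ge\E W-2h(\rho)$, and
\begin{equation}\label{e3}
 \log q-D_i(c\mid\xi)\le\E(a+a'-W)+2h(\rho).
\end{equation}

The term $\E(S1_A)$ in \eqref{e2} is the sum over $i$ of
$\E(a1_A(x)+a'1_A(\si_ix))$. Now
\[
 a1_A(x)+a'1_A(\si_ix)-(a+a'-W)
\]
equals $(a+a')/2$ if both ends are light, vanishes if exactly one is, and is at least
$-\log q$ if neither is. By \eqref{mix}, a fraction at most $\rho/50$ of all edges
have two heavy ends, and $m/50\le t/2$. Thus \eqref{e1}, \eqref{e2} and \eqref{e3} give
\[
 F(\xi\mid\pi)\ge\La+\tfrac12\rho t\log q-2mh(\rho)-2,
\]
where $\La$ is the sum over $i$ of
$\frac12\E\bigl((a+a')1_A(x)1_A(\si_ix)\bigr)$.

Write $\La^+=\max\{\La,0\}$. By \eqref{neg}, $\La\ge\La^+-2m\rho$. Also, by \eqref{qdef},
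\[
 2mh(\rho)+2m\rho\le6m\sqrt\rho\le1+9m^2\rho\le1+\tfrac14\rho t\log q.
\]
Hence $F(\xi\mid\pi)\ge\La^++\frac14\rho t\log q-3$. Finally, a fraction at most
$2\rho$ of the edges have a heavy end, so
\[
 J(\xi)\le2\La+4m\rho\log q\le320\bigl(\La^++\tfrac14\rho t\log q\bigr).\qedhere
\]
\end{proof}

\section{Removing the solution}

We can now show that rewiring keeps any given $k$-colouring but loses the planted
solution.

\begin{lemma}\label{l_rewire}
Let $X$ be the lift of $Y$ given by Theorem~\ref{th_plant}, let $b:V(X)\to[k]$, and set
$\al=(\pi,b^r)$. Let $Z$ be an $\al$-rewiring of one or more disjoint copies of $X$.
Then $Z$ is a lift of $Y$, and at every vertex $b^r$ takes the same value in $Z$ as it
did before rewiring.

Suppose also that in $Z$ we have $F(\be\mid\al)\ge-3$ for all $\be$ with at most
$|\C|+1$ values. Let $\eta$ be a $10^{-40}$-solution of $Z$, where either $Z$ is an
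expander with at least $100$ vertices, or $\eta$ is a solution. Then
$\dist(\eta,\pi)\le4\cdot10^{-7}$.
\end{lemma}
\begin{proof}
Any relation between $\al(x)$ and $\al(\si_ix)$ that holds throughout $X$ also holds
throughout $Z$. One such relation is $\pi(\si_ix)=\si_i\pi(x)$. Writing $\al_g$ for the
coordinate of $\al$ indexed by $g\in B_r$, others are $\al_{gs}(x)=\al_g(sx)$, for
$g\in B_{r-1}$ and $s=\si_i^{\pm1}$. By induction on the length of $g$, it follows that
$\al_g(x)=b(gx)$ in $Z$. This proves the first part.

By Lemma~\ref{l_desc}, $\eta$ agrees with some $\phi\circ\al$ outside a fraction
$1.5\cdot10^{-18}$ of the vertices. So $\phi\circ\al$ is a $4\cdot10^{-18}$-solution of
$Z$. This depends only on the laws of the pairs $(\al,\al\si_i)$, so the same is true in
$X$. By Theorem~\ref{th_plant}, $\dist(\phi\circ\al,\pi)\le3\cdot10^{-7}$ in $X$, and
therefore in $Z$.
\end{proof}

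\begin{proof}[Proof of Theorem~\ref{th_lab}]
Let $Y_1$ be given by Lemma~\ref{l_start}, with girth greater than $r$. Having defined
an expander $Y_j$, let $X_j$ be the lift given by Theorem~\ref{th_plant}. If
$\dH(\M_{k,r}(X_j),\M_{k,r}(Y_j))\le\delta$, then stop.

Otherwise, since $\M_{k,r}(Y_j)\subset\M_{k,r}(X_j)$, there is a $k$-colouring $b$ of
$X_j$ for which the law $\nu_j$ of $b^r$ is at distance more than $\delta$ from
$\M_{k,r}(Y_j)$. Set $\al=(\pi,b^r)$. Let $Y_{j+1}$ be an $\al$-rewiring of many copies
of $X_j$ satisfying the conclusions of Lemma~\ref{l_spec} and of Lemma~\ref{l_count},
the latter for some $Q>|\C|$. Then $Y_{j+1}$ is a lift of $Y_j$, and
$\nu_j\in\M_{k,r}(Y_{j+1})$.

If $u$ and $v$ have mean zero on every fibre of $Y_{j+1}$, then so do $\Pi u$ and
$\Pi v$. These are functions of $\al$, so their norms and $\ip{\Pi u}{P\Pi v}$ may be
computed in $X_j$. Hence
\[
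 \la(Y_{j+1}/Y_j)\le\la(X_j/Y_j)+1/300\le1/100.
\]
So $Y_{j+1}$ is an expander, and we may continue.

The sets $\M_{k,r}(Y_j)$ increase with $j$, so any two of the $\nu_j$ are more than
$\delta$ apart. They lie in a fixed compact simplex, so the process stops, at step
$\ell$, say. Set $X=X_\ell$ and $Y=Y_\ell$.

Suppose that $\eta$ is an $\eps$-solution of $Y$, where $\eps=10^{-43}$, and let $\pi_j$
be the projection from $Y$ to $Y_j$. We show by downward induction that
$\dist(\eta,\pi_j)\le50\eps$; this is trivial for $j=\ell$. If $\eta$ agrees with
$\phi\circ\pi_{j+1}$ outside a fraction $50\eps$ of the vertices, then $\phi$ is a
$101\eps$-solution of $Y_{j+1}$. Applying Lemma~\ref{l_rewire} to $\phi$ gives
\[
 \dist(\eta,\pi_j)\le50\eps+4\cdot10^{-7}\le1/5,
\]
and Lemma~\ref{l_gap} improves this to $50\eps$. The case $j=1$ yields a
$101\eps$-solution of $Y_1$, a contradiction.
\end{proof}

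\section{Local certification}

By a {\em network} we mean a connected graph whose edges carry directions and labels.
The vertices of an $n$-vertex network have distinct {\em identifiers}, assigned
arbitrarily. A {\em verifier of radius $r$} accepts or rejects at each vertex, as a
function of the ball of radius $r$ about that vertex, together with the identifiers
and certificates in it. It is a {\em scheme of size $s$} for a property if, whatever the
identifiers, a network has the property exactly when its vertices can be given $s$-bit
certificates that make every vertex accept.

\begin{theorem}\label{th_cert}
There is an absolute constant $K$ such that the following holds. For every $s\ge1$
there is a property of networks with maximum degree at most $K$ and at most $K$ edge
labels that has a scheme of radius $1$ and size $Ks$, but has no scheme of size $s$ of
any fixed radius $r$. Indeed, for every $r$ there is no such scheme on $n$-vertex
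networks once $n$ is large enough, even if the verifier knows $n$ and the identifiers
are $1,\ldots,n$.
\end{theorem}

The trade-off conjecture would give a scheme of radius $Ks$ and size $O(1)$, so it
fails for large $s$. If the vertices know $n$, then letting $s$ grow slowly with $n$
gives a single property for which it fails with any implied constant. The identifiers
are handled by Ramsey's theorem, as in Naor and Stockmeyer~\cite{NS}.

\begin{proof}
Let $\C$ be the code chosen in Section~\ref{sec_plant} for $k=4^s$. The edge labels are
$0,1,\ldots,m$. The property is that the vertices can be given words of $\C$ satisfying
all edges with non-zero labels. Using these words as certificates gives a scheme of
radius $1$ and size $O(s)$.

Fix $r$. Let $Y$ be given by Lemma~\ref{l_start}, with girth greater than $2r+1$, and fix
$y_0\in V(Y)$. Let $X$, with vertex set $V$, be a very large lift given by
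Theorem~\ref{th_plant} for radius $3r$. We turn $X$ into an $n$-vertex network as
follows. Attach a path, or {\em tail}, with more than $2r$ vertices to each vertex of
$\pi^{-1}(y_0)$, and join the far ends of the tails by a path. All new edges have label
$0$, and those of the tails point away from $V$. The same tails turn any lift of $Y$
with this vertex set and projection into a connected network, since $Y$ is connected.

Suppose that we have a scheme of radius $r$ and size $s$. We shall give each $x\in V$ a
distinct {\em name} $\iota(x)\in[N]$, where $N\ge|V|$ is chosen below and
$n\ge(2r+2)N$. The identifier of $x$ is $(2r+1)\iota(x)$. If $x$ has a tail, then for
$1\le j\le2r$ its $j$th vertex has identifier $(2r+1)\iota(x)-j$. The unused
identifiers go to the remaining vertices.

In any lift of $Y$, the decisions at $x$ and at the first $r$ vertices of its tail, if
any, depend only on $\pi(x)$, on the names $(\iota(gx))_{g\in B_r}$, and on the pattern
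of certificates on the vertices $gx$ and the first $2r$ vertices of their tails. Colour
each $|B_r|$-subset of $[N]$ by recording, for every $y\in V(Y)$ and every bijection from
$B_r$ to the subset, which patterns make all these vertices accept. The number of colours
is bounded in terms of $Y$, $r$ and $s$. So by Ramsey's theorem, for some $N$ independent
of $n$ and of the verifier, there is a monochromatic set of $|V|$ names.

Assign these names to $V$ in increasing order, one fibre after another. The vertices
$gx$, $g\in B_r$, lie in distinct fibres, so the relative order of their names is
determined by $\pi(x)$. Thus whether the vertices above all accept depends only on
$\pi(x)$ and the pattern of certificates.

Since $X$ has a solution, some assignment of certificates is accepted everywhere. Define
$b:V\to[4^s]$ by storing at each vertex its own certificate and at most one more: for
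$x\in\pi^{-1}(y_0)$ and $1\le j\le2r$, store that of the $j$th vertex of the tail of $x$
at $\si_1^jx$. These locations are distinct by the girth condition. The pattern of
certificates at $x$ is then a function of $\al(x)$, where $\al=(\pi,b^{3r})$.

The number of values of $\al$ is bounded independently of $|V|$. By Lemma~\ref{l_count},
$X$ therefore has an $\al$-rewiring $Z$ satisfying the entropy condition of
Lemma~\ref{l_rewire}. Keep all tails, identifiers and certificates. By the first part of
that lemma, the vertices of $V$ and the first $r$ vertices of each tail still accept. The
other vertices see no change. Hence $Z$ has a solution. By the second part of the lemma,
$Y$ has a $10^{-6}$-solution, a contradiction.
\end{proof}

\section{Further remarks and questions}

The sets $\M_{j,r}$ make sense for any probability measure preserving action of $\Gamma$,
using measurable colourings. Two actions are {\em weakly equivalent} if these sets have
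the same closures for all $j$ and $r$. Bowen~\cite{Bzero} showed that a generic action has
generating partitions of arbitrarily small entropy. Within a single weak equivalence
class the picture can be quite different.

\begin{corollary}
For every $k\ge2$ there is an ergodic action of $\Gamma$ such that no action weakly
equivalent to it has a generating partition into $k$ parts.
\end{corollary}
\begin{proof}
Take $X_n$ and $Y_n$ from Theorem~\ref{th_lab} with $r=n$ and $\delta=1/n$, and let $c_n$
be a solution of $X_n$. Along a subsequence, the law of $(c_n(gx))_{g\in\Gamma}$ converges
to an invariant measure on $\C^\Gamma$; this is our action. Any measurable colouring can be
approximated by one depending on finitely many coordinates, so its statistics are limits of
statistics of colourings of the $X_n$. In particular, \eqref{mix} holds, so the action is
ergodic.

Suppose that a weakly equivalent action has a generating $k$-colouring $b$. This action has
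measurable $\eps$-solutions for all $\eps>0$, so for some $r$ there is a function of $b^r$
that is a $10^{-44}$-solution. The law of $b^{r+1}$ can be approximated in $X_n$, and hence
in $Y_n$. So some $Y_n$ has a $10^{-43}$-solution, a contradiction.
\end{proof}

Our graph $Y$ is produced by an iteration, and is not a natural random graph. It would be
more satisfying if the first step were already enough.

\begin{question}
Can $Y$ in Theorem~\ref{th_lab} be taken to be a uniformly random $m$-graph?
\end{question}

Finally, because of the use of Ramsey's theorem, Theorem~\ref{th_cert} applies only when the
radius grows very slowly with $n$, while the positive result of~\cite{FF} needs radius at
least of order $\log n$.

\begin{question}
Does Theorem~\ref{th_cert} remain true for all radii $r=o(\log n)$?
\end{question}

\end{document}
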